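\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pf}{\noindent\textbf{Proof:}}{\hfill$\Box$\medbreak}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PU}{\mathbf{PU}(2,1)}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}

\title{Random 3-manifolds have no spherical CR uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a random $3$-manifold of Heegaard genus at least three, closed or with cusps, admits no spherical CR uniformization. In fact its fundamental group has no non-elementary discrete representation into $\PU$. The same holds for infinitely many hyperbolic knots in the $3$-sphere, and for all their hyperbolic Dehn fillings.
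\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

One of the lessons of geometrization is that the typical $3$-manifold is modeled on real hyperbolic space. This paper asks whether the typical $3$-manifold is also the boundary at infinity of a complex hyperbolic orbifold, and shows that it is not.

The boundary of the complex hyperbolic plane ${\bf H}^2_\C$ is a $3$-sphere, and a geometric structure modeled on the action of $\PU$ on that sphere is called a \emph{spherical CR structure}. A \emph{spherical CR uniformization} of a $3$-manifold $M$ is a homeomorphism $M\simeq\Gamma\backslash\Omega$, where $\Gamma\subset\PU$ is discrete, $\Omega\subset S^3$ is its domain of discontinuity, and $\Gamma$ acts freely on $\Omega$. As in~\cite{deraux}, we ask that $\Gamma$ be the image of the holonomy representation, which means that $\Omega$ is connected.

The first hyperbolic examples are due to Schwartz, who uniformized the Whitehead link complement, a closed hyperbolic manifold, and then infinitely many Dehn fillings, see~\cite{schwartz}. Deraux and Falbel~\cite{df} uniformized the figure eight knot complement, and asked which manifolds can be uniformized and how restrictive that requirement is. The list of examples has grown steadily since then, see for instance~\cite{parkerwill},~\cite{acosta}, and the recent papers~\cite{maxie} and~\cite{quijas}.

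Obstructions have been harder to find. Goldman~\cite{goldmanNil} ruled out Euclidean and Sol manifolds, using the solvability of their fundamental groups. For cusped hyperbolic manifolds, the usual approach is to compute the representations with unipotent boundary holonomy, one manifold at a time. This says nothing about other boundary holonomies, and Deraux~\cite{deraux} points out the lack of satisfactory evidence for non-existence. We know of no earlier example of a cusped hyperbolic manifold that cannot be uniformized.

We will show that uniformizable manifolds are exceptional, in the model of random $3$-manifolds of Dunfield and Thurston~\cite{dt}. Let $H$ be a handlebody of genus $g$ with boundary $S$. For $0\leq k\leq g$, let $C_k$ be the compression body obtained from a second copy of $H$ by drilling out the core circles of $k$ handles. For $w$ in the mapping class group $\Mod(S)$, set
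$$
M_k(w)=H\cup_w C_k .
$$
This manifold is closed if $k=0$, and is bounded by $k$ tori otherwise. Let $w_n=s_1\cdots s_n$ be a random walk on $\Mod(S)$, whose steps have a finitely supported law with support generating $\Mod(S)$ as a semigroup. A representation is called \emph{discrete} if its image is discrete, and it is then called \emph{elementary} if the limit set of its image has at most two points.

\begin{thm}\label{thm:random}
Let $g\geq 3$ and $0\leq k\leq g$. With probability tending to $1$ as $n\to\infty$, the interior of $M_k(w_n)$ is a hyperbolic manifold of finite volume, every discrete representation of its fundamental group into $\PU$ is elementary, and it admits no spherical CR uniformization.
\end{thm}

The method also applies to knots in the $3$-sphere, where it gives a sharp contrast with the figure eight knot.

\begin{thm}\label{thm:knots}
For every $t\geq 2$, there are infinitely many hyperbolic knots $K\subset S^3$ of tunnel number $t$ such that every discrete representation $\pi_1(S^3\setminus K)\to\PU$ is elementary. Neither $S^3\setminus K$ nor any of its hyperbolic Dehn fillings admits a spherical CR uniformization.
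\end{thm}

No assumption is made on the kernel or on the boundary holonomy of the representations, and their images are not assumed to be geometrically finite. Behind both results is an obstruction that depends on only two curves of a Heegaard diagram. We denote by $\PML$ the space of projective measured laminations on $S$.

\begin{thm}\label{thm:pattern}
Let $g\geq 3$. There are non-empty open sets $U,U'\subset\PML$ with the following property. Suppose $M$ has a Heegaard splitting along $S$, one side is a handlebody with a meridian in $U$, and the other side has a meridian in $U'$. Then every discrete representation $\pi_1(M)\to\PU$ is elementary.
\end{thm}

These statements are specific to complex dimension two, since every hyperbolic $3$-manifold group is a discrete subgroup of $\mathbf{PO}(3,1)\subset\mathbf{PU}(3,1)$. We do not rule out spherical CR structures with non-discrete holonomy. We also leave genus two open; the hypothesis $g\geq3$ is used only in Lemma~\ref{lem:primitive}.

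The proof has three steps. A representation of $\pi_1(M)$ is far from faithful on $\pi_1(S)$, since it kills all the meridians. In section~\ref{sec:kernels} we show that if the gluing map contains a suitable long word, then \emph{every} non-elementary discrete representation is faithful on a large ball, in the marking of $S$ found at some place along that word. The pants decompositions used there are inspired by Gallo, Kapovich and Marden~\cite{gkm}, and the twisting argument goes back to Baumslag~\cite{baumslag}.

In section~\ref{sec:limits} we pass to a limit, and get a discrete faithful representation of $\pi_1(S)$ whose orbit under a pseudo-Anosov map is bounded. This adapts Otal's proof~\cite{otal} of Thurston's double limit theorem~\cite{thurston}.

In real hyperbolic space such representations exist; they are the fiber groups of mapping tori. In section~\ref{sec:kahler} we show that the K\"ahler structure of ${\bf H}^2_\C$ forbids them. The model is the classical argument that bounds the number of ends of a K\"ahler manifold by means of pluriharmonic functions, see~\cite{gromov},~\cite{nr}, and~\cite{kapovich} for complex hyperbolic manifolds. In our situation the group of the mapping torus does not act on ${\bf H}^2_\C$, so we make it act on a measured family of copies of ${\bf H}^2_\C$, in the spirit of~\cite{shalom}. The spectral gap needed there is a theorem of Bowen~\cite{bowen}. The three steps are put together in section~\ref{sec:proofs}.

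\section{Basics on isometries and mapping classes}\label{sec:basics}

Throughout the paper, $S$ has genus $g\geq 3$, and we write $\pi=\pi_1(S)$, $G=\PU$ and $X={\bf H}^2_\C$.

\subsection{Discrete subgroups of $\PU$}\label{sec:discrete}

We normalize the sectional curvature of $X$ to lie in $[-4,-1]$, so that balls of radius $r$ have volume $O(e^{4r})$. We fix a point $o\in X$, and denote by $\omega$ the K\"ahler form. The following facts are standard, see~\cite{goldman} and~\cite{kapovich}.

An element $a$ of infinite order in a discrete group $\Gamma$ is loxodromic or parabolic. We write $a^+$ and $a^-$ for its attracting and repelling fixed points, which coincide in the parabolic case. If an element of $\Gamma$ sends one of the points $a^\pm$ into $\{a^+,a^-\}$, then it preserves that set. The group $\Gamma$ is elementary if and only if all its elements do so. If $\Gamma$ is non-elementary, then its limit set $\Lambda$ is perfect, and the pairs $(a^+,a^-)$ with $a\in\Gamma$ loxodromic are dense in $\Lambda\times\Lambda$.

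We write $a_n\leadsto(p,q)$ if $a_no\to p$ and $a_n^{-1}o\to q$, with $p,q\in\partial_\infty X$. If moreover $p\neq q$, then $a_n$ is loxodromic for large $n$, with $a_n^+\to p$ and $a_n^-\to q$. If $a_n\leadsto(p,q)$, $b_n\leadsto(p',q')$ and $q\neq p'$, then $a_nb_n\leadsto(p,q')$. We will often use the following special case, for $a$ loxodromic or parabolic:
\begin{equation}\label{eq:lox}
\text{if } b(a^+)\neq a^-, \text{ then } ba^n \text{ is loxodromic for large } n, \text{ and } (ba^n)^-\to a^-.
\end{equation}

By the Margulis lemma, there is an $\varepsilon_0>0$ such that elements of a discrete group that move a common point less than $\varepsilon_0$ generate an elementary group. An elementary discrete group is either finite, hence abelian up to bounded index by Jordan's theorem, or solvable of bounded length. So there is a non-trivial word $W$ in two letters that vanishes identically on all elementary discrete groups. Two non-commuting elements $\gamma,\gamma'\in\pi$ generate a free group, so $W(\gamma,\gamma')\neq1$.

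The \emph{Toledo invariant} of $\rho:\pi\to G$ is $\tau(\rho)=\int_Sf^*\omega$, where $f:\tilde S\to X$ is any smooth $\rho$-equivariant map. It is continuous in $\rho$, invariant under $\Mod(S)$, and zero if $\rho$ factors through a free group.

\subsection{Mapping classes}\label{sec:mcg}

We fix a hyperbolic metric on $S$, and represent mapping classes by automorphisms of $\pi$; the choice of representative will never matter. A pseudo-Anosov class $\theta$ acts on $\PML$ with north-south dynamics, and we write $\theta^\pm$ for its fixed points. If $f(\theta^+)\neq\theta^-$, then $f\theta^n$ is pseudo-Anosov for large $n$. For a non-elementary subgroup of $\Mod(S)$, the pairs $(\theta^+,\theta^-)$ are dense in the square of its limit set, see~\cite{mp}.

The support of $\theta^+$ is a minimal geodesic lamination whose complementary regions are ideal polygons. A geodesic that does not cross it is a leaf or a diagonal of one of these polygons. Such a geodesic is simple, and each of its half-lines accumulates on the whole lamination.

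\subsection{The standard splitting of the sphere}\label{sec:splitting}

Let $P\subset S^2\subset S^3$ be a sphere with $g+1$ holes. We take $H=P\times[-1,1]$, and let $V$ be the complementary handlebody, so that $S^3=H\cup_SV$. We denote by $\Mod(V)$ the group of mapping classes of $S$ that extend over $V$. It is non-elementary~\cite{masur}, and it contains the Dehn twists about meridians of $V$.

Every automorphism of the free group $\pi_1(H)$ is induced, up to conjugation, by an orientation-preserving homeomorphism of $S^3$ that preserves $H$ and $V$. Indeed $H$ is a regular neighborhood of a planar rose. Permuting the petals, flipping one, or sliding one over its neighbor gives another planar spine of $H$, and all marked planar roses have ambient isotopic neighborhoods.

\begin{lem}\label{lem:psi}
There is a pseudo-Anosov class $\psi\in\Mod(V)$ whose action on $H^1(S;\R)$ has no eigenvalue of modulus one.
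\end{lem}

\begin{pf}
Take a matrix in $GL_g(\Z)$ with no eigenvalue of modulus one, for instance a block sum of companion matrices of $x^2-3x+1$ and $x^3-x-1$. Some $f\in\Mod(V)$ induces it on $H_1(V)$. The eigenvalues of $f$ on $H_1(S)$ are those of the matrix and their inverses.

A separating meridian of $V$ and its image under a high power of a pseudo-Anosov element of $\Mod(V)$ fill $S$. The Dehn twists about these two curves generate a non-elementary subgroup of $\Mod(V)$ that acts trivially on homology. Choose a pseudo-Anosov $\theta$ in that subgroup with $f(\theta^+)\neq\theta^-$, and take $\psi=f\theta^n$ with $n$ large.
\end{pf}

We fix such a $\psi$ for the rest of the paper, and write $\lambda^\pm=\psi^\pm$. The letter $\M$ stands for either $\Mod(S)$ or $\Mod(V)$; the second case is needed only for knots.

\begin{dfn}
Let $\D$ be the set of non-elementary discrete representations $\rho:\pi\to G$ such that $\rho\circ\varphi$ factors through $\pi_1(H)$ for some $\varphi\in\M$.
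\end{dfn}

The set $\D$ is invariant under $\M$, and its elements have Toledo invariant zero.

\section{Action of mapping classes on kernels}\label{sec:kernels}

The goal of this section is to prove the following. Its point is that a single word works for all representations.

\begin{prop}\label{prop:word}
Let $\Sigma$ be a set that generates the group $\M$, and let $F\subset\pi\setminus\{1\}$ be finite. There is a finite sequence $\sigma_1,\dots,\sigma_m\in\Sigma$ such that, for every $\rho\in\D$, there is a $j\in\{0,\dots,m\}$ for which the kernel of $\rho\circ\sigma_1\circ\dots\circ\sigma_j$ is disjoint from $F$.
\end{prop}

\subsection{A pants decomposition}

\begin{lem}\label{lem:primitive}
Let $\rho:\pi_1(H)\to G$ be discrete and non-elementary. Then some element of some basis of $\pi_1(H)$ has image of infinite order.
\end{lem}

\begin{pf}
Suppose not. We first claim that in any basis, any $g-1$ elements generate a subgroup $B$ with finite image. Let $x$ be the remaining basis element. If $\rho(B)$ is infinite, it contains an element $a$ of infinite order with $\rho(x)(a^+)\neq a^-$. When $\rho(B)$ is non-elementary, this follows from the density of pairs of fixed points. When it is elementary, any $a$ of infinite order will do, because $\rho(x)$ cannot preserve the limit set of $\rho(B)$. By~\eqref{eq:lox}, some element of $xB$ has loxodromic image. Such an element belongs to a basis, so the claim follows.

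Since $g\geq3$, the images of any two elements of a basis have a common fixed point in $X$. If one basis element had a unique fixed point, the whole group would fix it, which is impossible. So all non-trivial images of basis elements are complex reflections in lines. In a given basis their mirrors cannot all coincide, so two of them, $r_1$ and $r_2$, have distinct mirrors meeting at a point $p$.

Suppose $r_1r_2v=v$ for some $v\in T_pX$. Then $(r_2-1)v=(r_1^{-1}-1)v$ is orthogonal to both mirrors, hence zero. So $v$ is tangent to both mirrors, and $v=0$. Therefore $p$ is the unique fixed point of $r_1r_2$, which is the image of a basis element. This is a contradiction.
\end{pf}

\begin{lem}\label{lem:pants}
For every $\rho\in\D$, there is a pants decomposition of $S$ such that the Dehn twists about its curves are in $\M$, its curves have loxodromic image, and its pairs of pants have non-elementary image.
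\end{lem}

\begin{pf}
We may assume that $\rho$ factors through $\pi_1(H)=\pi_1(P)$. Let $x_1,\dots,x_g$ be the standard basis of $\pi_1(P)$, and set $y_k=x_1\cdots x_k$. The curves $y_2,\dots,y_{g-1}$ cut $P$ into pairs of pants with boundaries $y_{k-1},x_k,y_k$, for $2\leq k\leq g$. Doubling gives a pants decomposition of $S$ by meridians of $V$.

By section~\ref{sec:splitting}, any change of basis can be realized in $\Mod(V)$. So it is enough to find a basis in which all $x_k$ and $y_k$ are loxodromic and all groups $\langle y_{k-1},x_k\rangle$ are non-elementary. Here we omit $\rho$ from the notation.

By Lemma~\ref{lem:primitive} we may assume that $x_1$ has infinite order, and after reordering, that $\langle x_1,x_2\rangle$ is non-elementary. By~\eqref{eq:lox}, $x_2x_1^n$ is loxodromic for all large $n$. Replacing $(x_1,x_2)$ by $(x_2x_1^n,x_1)$, we may assume that $x_1$ is loxodromic. Now replace $x_2$ by $x_2x_1^n$ with $n$ large. Then $x_2$ and $y_2$ are loxodromic.

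For $k=3,\dots,g$ in turn, choose a loxodromic $a\in\langle x_1,x_2\rangle$ with
$$
x_k(a^+)\neq a^-,\qquad y_{k-1}x_k(a^+)\neq a^-,\qquad a^-\neq y_{k-1}^\pm,
$$
and replace $x_k$ by $x_ka^n$ with $n$ large. By~\eqref{eq:lox}, the new $x_k$ and $y_k$ are loxodromic, and $x_k^-$ is not fixed by $y_{k-1}$.
\end{pf}

\subsection{Twisting}

\begin{lem}\label{lem:twist}
For every $\rho\in\D$ and every finite $F\subset\pi\setminus\{1\}$, there is a $\varphi\in\M$ such that the kernel of $\rho\circ\varphi$ is disjoint from $F$.
\end{lem}

\begin{pf}
Realize the pants decomposition of Lemma~\ref{lem:pants} by geodesics, and let $\gamma\in F$. The intersection number $i(\psi^m\gamma,\lambda^+)$ tends to $0$ as $m\to\infty$. Hence no limit of the closed geodesics $\psi^m\gamma$ crosses $\lambda^+$. Every such limit is simple, and crosses the pants curves transversally in both directions. By compactness of the unit tangent bundle, for $m$ large the geodesic $\psi^m\gamma$ crosses the pants curves and is cut by them into simple arcs. Fix an $m$ that works for all $\gamma\in F$, and write $\gamma'=\psi^m\gamma$.

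The axis of $\gamma'$ in $\tilde S$ crosses a sequence of lifts of pants curves. Let $c_i$, $i\in\Z$, generate their stabilizers, and point to the same side of the axis. We have $c_{i+r}=\gamma'c_i\gamma'^{-1}$ for some $r\geq1$. If $T$ is the product of the twists about the pants curves, in the appropriate direction, then $T^n\gamma'$ is conjugate to
$$
c_1^nc_2^n\cdots c_r^n\,\gamma' .
$$

Two consecutive elements $c_i,c_{i+1}$ are joined by a simple arc in a pair of pants. If the arc joins distinct boundary components, they generate the group of that pair of pants. Otherwise $c_{i+1}=dc_i^{\pm1}d^{-1}$, where $c_i$ and $d$ generate that group. Its image is non-elementary, so in both cases $\rho(c_i)$ and $\rho(c_{i+1})$ have no common fixed point. It follows that
$$
\rho(c_1^n\cdots c_r^n\gamma')\leadsto\big(\rho(c_1)^+,\rho(c_0)^-\big),
$$
and these two points are distinct. So $\rho(T^n\psi^m\gamma)$ is loxodromic for all $\gamma\in F$ and large $n$.
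\end{pf}

\subsection{Proof of Proposition~\ref{prop:word}}

Let $R={\rm Hom}(\pi,PGL_3(\C))$, with the Zariski topology, and let $Z\subset R$ be the closed set of representations whose kernel meets $F$. A \emph{word} will mean a finite, possibly empty, product of elements of $\Sigma$, without inverses.

Let $Z^*$ be the set of $\rho\in R$ such that $\rho\circ u\in Z$ for every word $u$. It is closed and invariant under conjugation, and $Z^*\circ\sigma\subset Z^*$ for $\sigma\in\Sigma$. The descending chain of closed sets $Z^*\circ\sigma^n$ stabilizes, so $Z^*\circ\sigma=Z^*$. Hence $Z^*$ is invariant under $\M$. By Lemma~\ref{lem:twist}, it is disjoint from $\D$.

Call a closed set $Y\subset R$ \emph{good} if there is a word $v$ such that every $\rho\in Y\cap\D$ satisfies $\rho\circ v'\notin Z$ for some prefix $v'$ of $v$. We want to show that $R$ is good. We prove that every closed $Y$ is good, by induction on the pair formed by its dimension and its number of components of top dimension. The empty set is good.

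We may replace $Y$ by the closure of $Y\cap\D$. Choose $\rho\in\D$ in a component of $Y$ of top dimension, and a word $u$ with $\rho\circ u\notin Z$. The set $Y'=(Y\circ u)\cap Z$ is smaller than $Y$ for the induction, so it is good, with some word $u'$. Then the word $uu'$ shows that $Y$ is good. \hfill$\Box$

\section{Double limits}\label{sec:limits}

Fix a finite symmetric generating set $A$ of $\pi$, and set
$$
|\rho|_x=\max_{s\in A}d(x,\rho(s)x),\qquad e(\rho)=\inf_{x\in X}|\rho|_x .
$$
Let $\K_E$ be the set of discrete faithful representations with $|\rho|_o\leq E$. A sequence $(\rho_n)$ is \emph{asymptotically faithful} if each $\gamma\neq1$ lies in only finitely many of the kernels.

\begin{lem}\label{lem:chuckrow}
For every $E$ there is an open neighborhood $O$ of the identity in $G$ with the following property. If an asymptotically faithful sequence of discrete representations with $|\rho_n|_o\leq E$ converges to $\rho$, then $\rho(\gamma)\notin O$ for all $\gamma\neq1$. In particular $\rho\in\K_E$, the set $\K_E$ is compact, and the image of each of its elements meets $O$ only in the identity.
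\end{lem}

\begin{pf}
Choose $O$ so that $aba^{-1}$ moves $o$ less than $\varepsilon_0$ whenever $b\in O$ and $d(o,ao)\leq E$. Suppose $\gamma\neq 1$ and $\rho(\gamma)\in O$. Since $\pi$ has no non-trivial cyclic normal subgroup, some $s\in A$ is such that $\gamma'=s\gamma s^{-1}$ does not commute with $\gamma$. For large $n$, the elements $\rho_n(\gamma)$ and $\rho_n(\gamma')$ generate an elementary group. Then $\rho_n$ kills $W(\gamma,\gamma')\neq1$, a contradiction.
\end{pf}

A discrete faithful representation of $\pi$ has no fixed point at infinity. Hence
\begin{equation}\label{eq:center}
\begin{gathered}
\text{if $\rho_n\to\rho$ with $\rho$ discrete and faithful,}\\
\text{and $|\rho_n|_{x_n}$ is bounded, then $x_n$ is bounded.}
\end{gathered}
\end{equation}

\begin{dfn}
A \emph{$\psi$-sequence} is an asymptotically faithful sequence of discrete representations $\rho_n:\pi\to G$ for which there are simple closed curves $a_n\to\lambda^+$ and $b_n\to\lambda^-$ in $\PML$ with $\rho_n(a_n)=\rho_n(b_n)=1$.
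\end{dfn}

\begin{prop}\label{prop:double}
If $(\rho_n)$ is a $\psi$-sequence, then $e(\rho_n)$ is bounded.
\end{prop}

\begin{pf}
Suppose that $e_n=e(\rho_n)\to\infty$ along a subsequence. Divide the metric of $X$ by $e_n$, and take the limit along a non-principal ultrafilter, based at points that almost realize $e(\rho_n)$. This gives an action of $\pi$ on a real tree without a global fixed point~\cite{bestvina},~\cite{paulin}. Let $\mathcal T$ be the minimal invariant subtree.

We check that arc stabilizers are cyclic. Suppose two non-commuting elements fix an arc. Their images under $\rho_n$ move the endpoints of a segment of length comparable to $e_n$ by $o(e_n)$. Since geodesics in $X$ converge exponentially, they act on the middle third of that segment as translations, up to an error that tends to $0$. Take two non-commuting elements $\gamma,\gamma'$ in the commutator subgroup of the free group they generate. Then $\rho_n(\gamma)$ and $\rho_n(\gamma')$ move the midpoint less than $\varepsilon_0$, so $\rho_n$ kills $W(\gamma,\gamma')$, a contradiction.

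By Skora's theorem~\cite{skora}, a minimal action of $\pi$ on a real tree with cyclic arc stabilizers is dual to a measured geodesic lamination $\mu$. Fix $z_*\in\tilde S$ outside the lift of $\mu$. There are then points $x_n\in X$ such that, along the ultrafilter,
\begin{equation}\label{eq:tree}
\frac{1}{e_n}\,d\big(\rho_n(\gamma)x_n,\rho_n(\gamma')x_n\big)\longrightarrow\mu[\gamma z_*,\gamma'z_*]
\end{equation}
for all $\gamma,\gamma'\in\pi$, where the right side is the transverse measure of a geodesic segment. The support of $\mu$ differs from that of $\lambda^+$ or from that of $\lambda^-$. By symmetry we assume the former, so that $\mu$ crosses $\lambda^+$.

Let $C$ bound the transverse measure of all segments of length at most ${\rm diam}\,S$. We claim that there is an $L$ such that, for large $n$, every segment of length $L$ of the geodesic $a_n$ has transverse measure at least $4C+2$. Otherwise, a limit of longer and longer segments would be a complete geodesic of finite transverse measure. It lies in a Hausdorff limit of the $a_n$, which is a lamination containing the support of $\lambda^+$, so it does not cross $\lambda^+$. It therefore accumulates on all of $\lambda^+$, and has infinite transverse measure. This proves the claim.

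On the axis of $a_n$ in $\tilde S$, choose consecutive points $z_j$, $j\in\Z$, at distances between $L$ and $2L$, off the lifts of closed leaves of $\mu$. Choose $\gamma_j\in\pi$ with $d(z_j,\gamma_jz_*)\leq{\rm diam}\,S$. We make both choices periodic under a power of $a_n$. The number $\delta_{i,j}=\mu[\gamma_iz_*,\gamma_jz_*]$ differs from $\mu[z_i,z_j]$ by at most $2C$. Since transverse measure is additive along the axis,
$$
\delta_{j-1,j+1}\geq\max(\delta_{j-1,j},\delta_{j,j+1})+2 .
$$
The elements $\gamma_j^{-1}\gamma_{j\pm1}$ lie in a finite set that does not depend on $j$ or $n$. By~\eqref{eq:tree}, for arbitrarily large $n$ the points $q_j=\rho_n(\gamma_j)x_n$ satisfy
$$
d(q_{j-1},q_{j+1})\geq\max\big(d(q_{j-1},q_j),d(q_j,q_{j+1})\big)+e_n\quad\text{for all }j.
$$
Once $e_n$ is large compared with the hyperbolicity constant of $X$, this forces $d(q_0,q_j)$ to grow linearly with $j$, see~\cite[Chapter~5]{gh}. But the sequence $q_j$ is periodic, because $\rho_n(a_n)=1$.
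\end{pf}

\begin{prop}\label{prop:limit}
If there is a $\psi$-sequence with $\tau(\rho_n)=0$ for all $n$, then there is a discrete faithful $\rho:\pi\to G$ with $\tau(\rho)=0$ and $\sup_{k\in\Z}e(\rho\circ\psi^k)<\infty$.
\end{prop}

\begin{pf}
There is a constant $E$ such that $\limsup e(\rho_n)<E$ for every $\psi$-sequence. Otherwise a diagonal argument would give a $\psi$-sequence that contradicts Proposition~\ref{prop:double}.

After conjugating and extracting, the given sequence converges to some $\rho\in\K_E$, by Lemma~\ref{lem:chuckrow}, and $\tau(\rho)=0$. For each $k$, the sequence $(\rho_n\circ\psi^k)$ is again a $\psi$-sequence. So for large $n$ there are points $x_n$ with $|\rho_n\circ\psi^k|_{x_n}<E$. They are bounded by~\eqref{eq:center}, hence $e(\rho\circ\psi^k)\leq E$.
\end{pf}

\section{Bounded orbits of the pseudo-Anosov map}\label{sec:kahler}

This is the only section that uses the K\"ahler geometry of $X$.

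\begin{thm}\label{thm:bounded}
Let $\rho:\pi\to G$ be discrete and faithful, with $\tau(\rho)=0$. Then $\sup_{k\in\Z}e(\rho\circ\psi^k)=\infty$.
\end{thm}

We assume that $e(\rho\circ\psi^k)<E$ for all $k$, and derive a contradiction. Let $N$ be the mapping torus of $\psi$, which is a closed hyperbolic $3$-manifold~\cite{thurston}. Its group $\Pi$ is generated by $\pi$ and an element $t$ with $t\gamma t^{-1}=\psi(\gamma)$. The centralizer of $\pi$ in $\Pi$ is trivial.

We will map $\tilde N$ into $X$, and consider the winding number of the resulting hypersurface. The K\"ahler form will show that this function is integrable after subtracting a constant. The hyperbolic volume of $N$ will show that it is not.

\subsection{A compact family of configurations}

For $E'>0$, let $\Xi$ be the set of maps $y:\Pi\to G$ such that
\begin{enumerate}
\item $y(1)=1$, and $y(\gamma\eta)=y(\gamma)y(\eta)$ for $\gamma\in\pi$, $\eta\in\Pi$;
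\item $d(y(\eta)o,y(\eta s)o)\leq E'$ for $\eta\in\Pi$, $s\in A\cup\{t\}$;
\item the representation $\rho_y=y|_\pi$ is discrete and faithful, with $\tau(\rho_y)=0$.
\end{enumerate}
By Lemma~\ref{lem:chuckrow}, $\Xi$ is compact in the product topology.

It is non-empty if $E'$ is large. To see this, choose $g_k\in G$ with $|\rho\circ\psi^k|_{g_ko}\leq E$, conjugate $\rho$ so that $g_0=1$, and set $y(\gamma t^k)=\rho(\gamma)g_k$. Only condition (2) for $s=t$ needs checking. The representations $\rho'_k=g_k^{-1}(\rho\circ\psi^k)g_k$ lie in the compact set $\K_E$, and $|\rho_k'\circ\psi|_x\leq E$ at the point $x=g_k^{-1}g_{k+1}o$. By~\eqref{eq:center}, these points are bounded.

The group $\Pi$ acts on $\Xi$ and on $\Xi\times X$ by
$$
(\eta y)(\zeta)=y(\eta^{-1})^{-1}y(\eta^{-1}\zeta),\qquad
\eta\cdot(y,x)=\big(\eta y,\,y(\eta^{-1})^{-1}x\big).
$$
The subgroup $\pi$ fixes every $y$, and acts on $\{y\}\times X$ by $\rho_y$. So the action on $\Xi$ factors through $\Z$, and it has an ergodic invariant probability measure $\nu$.

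The points $p_\eta(y)=y(\eta)o$ are equivariant, in the sense that $\zeta\cdot(y,p_\eta(y))=(\zeta y,p_{\zeta\eta}(\zeta y))$.

\begin{lem}\label{lem:count}
For each $r$, the number of $\eta\in\Pi$ with $d(x,p_\eta(y))\leq r$ is bounded independently of $x\in X$ and $y\in\Xi$.
\end{lem}

\begin{pf}
By equivariance, and after doubling $r$, we may assume $x=o$. If $d(o,p_\eta(y))\leq r$ and $s\in A$, then $\rho_y(\eta s\eta^{-1})=y(\eta s)y(\eta)^{-1}$ moves $o$ at most $2r+E'$. By Lemma~\ref{lem:chuckrow}, the number of elements of $\pi$ with that property is uniformly bounded. The elements $\eta s\eta^{-1}$, $s\in A$, determine $\eta$.
\end{pf}

\subsection{Integration}

By Lemma~\ref{lem:count} and the volume growth of $X$, the formula
$$
\phi_\eta(y,x)=\frac{\cosh^{-5}d(x,p_\eta(y))}{\sum_{\zeta\in\Pi}\cosh^{-5}d(x,p_\zeta(y))}
$$
defines an equivariant partition of unity, smooth in $x$ (here $\cosh^{-5}=1/\cosh^5$). It satisfies
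\begin{equation}\label{eq:log}
|d\phi_\eta|\leq10\,\phi_\eta ,
\end{equation}
with similar bounds on higher derivatives. Moreover $\phi_1$ is bounded below on $\Xi\times B(o,r)$ for each $r$.

A \emph{field} is a measurable $\Pi$-invariant family $(u_y)_{y\in\Xi}$ of functions, forms or measures on $X$. All derivatives are taken along $X$. For a field of functions, $4$-forms or measures, we set
$$
I(u)=\int_\Xi\int_X\phi_1u_y\,d\nu(y).
$$
This is the integral over $\Pi\backslash(\Xi\times X)$, and the spaces $L^1$ and $L^2$ will refer to it. Since $\nu$ is invariant, we have the unfolding formula
\begin{equation}\label{eq:unfold}
I\Big(\sum_{\eta\in\Pi}\eta^*\Phi\Big)=\int_\Xi\int_X\Phi\,d\nu
\end{equation}
for any integrable $\Phi$. In particular, any other equivariant partition of unity gives the same $I$. If a field $u$ vanishes at distance more than $r$ from the points $p_\eta$, then $I(|u|)\leq\int_\Xi\int_{B(o,r)}|u_y|\,d\nu$.

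\begin{lem}\label{lem:stokes}
Let $\theta$ be a field of $3$-forms such that $d\theta$ is a field of measures. If $I(|\theta|)$ and $I(|d\theta|)$ are finite, then $I(d\theta)=0$.
\end{lem}

\begin{pf}
By~\eqref{eq:log}, the form $\phi_1\theta_y$ and its differential are integrable on the complete manifold $X$ for almost every $y$. Integrating by parts and using~\eqref{eq:unfold}, we get
$$
I(d\theta)=-\int_\Xi\int_Xd\phi_1\wedge\theta_y\,d\nu=-I\Big(\sum_\eta d\phi_\eta\wedge\theta\Big)=0,
$$
since $\sum_\eta d\phi_\eta=0$.
\end{pf}

Fields on $\tilde N$ are defined in the same way, using the diagonal action on $\Xi\times\tilde N$. Their integral, denoted by $I_N$, can be computed over $\Xi$ times a fundamental domain in $\tilde N$. It also satisfies Lemma~\ref{lem:stokes}.

We will use the following case of the main theorem of~\cite{bowen}, see the remark on complex hyperbolic space in the introduction of that paper. \emph{The Cheeger constants of the manifolds $\Gamma\backslash X$, with $\Gamma\subset G$ discrete and isomorphic to a closed surface group, have a positive lower bound.} (The hypotheses are that cocompact lattices in $G$ have positive second $L^2$-Betti number, and that surface groups and their finitely generated subgroups do not.) By Cheeger's inequality, there is a $C_0$ such that
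\begin{equation}\label{eq:bowen}
\int_{X_y}v^2\leq C_0\int_{X_y}|dv|^2
\end{equation}
for all $y\in\Xi$ and all $v\in W^{1,2}(X_y)$, where $X_y=\rho_y(\pi)\backslash X$.

Let $\mathcal H$ be the Hilbert space of fields of functions with $I(v^2+|dv|^2)<\infty$.

\begin{lem}\label{lem:poincare}
For $v\in\mathcal H$, we have $I(v^2)\leq2C_0\,I(|dv|^2)$.
\end{lem}

\begin{pf}
We write $\iint$ for $\int_\Xi\int_{X_y}$. The functions $\Phi_k=\sum_{\gamma\in\pi}\phi_{\gamma t^k}$ form a partition of unity on $X_y$, and $\iint\Phi_ku=I(u)$ for every field $u\geq0$. Set $\Theta=\sum_{|k|\leq K}\Phi_k$. Applying~\eqref{eq:log} to $\Theta$ and to $1-\Theta$ gives $|d\Theta|^2\leq100\,\Theta(1-\Theta)$.

The numbers $m_j=\iint\Phi_0\Phi_jv^2$ have finite sum $I(v^2)$. By invariance under $t$,
$$
\iint\Theta(1-\Theta)v^2=\sum_{j\in\Z}m_j\min(|j|,2K+1)=o(K).
$$
Therefore
\begin{align*}
\iint\Theta^2v^2&=(2K+1)\,I(v^2)-o(K),\\
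\iint|d(\Theta v)|^2&\leq2(2K+1)\,I(|dv|^2)+o(K).
\end{align*}
Apply~\eqref{eq:bowen} to $\Theta v$, and let $K\to\infty$.
\end{pf}

\subsection{The winding number}

Choose an equivariant partition of unity $(\kappa_\eta)_{\eta\in\Pi}$ on $\tilde N$ by smooth functions with compact support. For $z\in\tilde N$, let $f_y(z)\in X$ be the center of mass of the points $p_\eta(y)$ with weights $\kappa_\eta(z)$. The maps $f_y:\tilde N\to X$ are smooth and form an equivariant family. By compactness they are uniformly Lipschitz, and $f_y(z)$ is uniformly close to $p_\eta(y)$ when $\kappa_\eta(z)\neq0$.

By Lemma~\ref{lem:count}, each $f_y$ is proper, and it defines a closed integral $3$-current whose mass on unit balls is uniformly bounded. Since $X$ is diffeomorphic to $\R^4$, this current is a boundary. In other words, there is an integer-valued function $\chi_y$ on $X$, locally of bounded variation, such that
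$$
\int_Xd\chi_y\wedge\beta=\int_{\tilde N}f_y^*\beta
$$
for all compactly supported $3$-forms $\beta$. The function $\chi_y$ is defined only up to an additive constant, but $d\chi$ is a field.

Let $\overline\chi_y$ be the average of $\chi_y$ against a smooth radial kernel of mass one, supported in the unit ball. Then
$$
\alpha=d\overline\chi\qquad\text{and}\qquad w=\chi-\overline\chi
$$
are fields. Both vanish outside a bounded neighborhood of the points $p_\eta$. The mass bound shows that $\alpha$ is bounded and, by the Poincar\'e inequality on balls, that $|w|$ has uniformly bounded integral on unit balls. Hence $\alpha\in L^1\cap L^2$ and $w\in L^1$.

\begin{lem}\label{lem:dual}
Let $\beta$ be a field of smooth closed $3$-forms such that $\sup_{B(o,r)}|\beta_y|$ is $\nu$-integrable for every $r$. Then $I(\alpha\wedge\beta)=I_N(f^*\beta)$.
\end{lem}

\begin{pf}
Lemma~\ref{lem:stokes} applies to $w\beta$, and gives $I(\alpha\wedge\beta)=I(d\chi\wedge\beta)$. The right side equals $\int_\Xi\int_{\tilde N}(\phi_1\circ f_y)f_y^*\beta_y\,d\nu$. This is $I_N(f^*\beta)$, since the functions $\phi_\eta\circ f_y$ form an equivariant partition of unity.
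\end{pf}

\subsection{A harmonic function}

By Lemma~\ref{lem:poincare}, $d\mathcal H$ is closed in $L^2$. Let $v\in\mathcal H$ be such that $\alpha-dv$ is orthogonal to $d\mathcal H$, and set
$$
u_y=\overline\chi_y-v_y .
$$
Then $du=\alpha-dv$ is a field in $L^2$. We can test the orthogonality against the sum of the translates of $b(y)h(x)$, where $b$ is bounded and $h\in C_c^\infty(X)$; this sum is in $\mathcal H$ by Lemma~\ref{lem:count}. By~\eqref{eq:unfold}, we find that $u_y$ is harmonic for almost every $y$. In particular $u_y$ and $v_y$ are smooth.

\begin{prop}\label{prop:constant}
For almost every $y$, the function $u_y$ is constant.
\end{prop}

\begin{pf}
Let $\theta=d^cu$. The interior estimates for harmonic functions give
$$
\sup_{B(x,1)}\big(|\theta|^2+|d\theta|^2\big)\leq C\int_{B(x,2)}|du|^2 .
$$
By~\eqref{eq:log}, $\phi_1$ varies by a bounded factor on balls of radius $2$, so $d\theta\in L^2$. Since $\phi_1$ is bounded below on $B(o,r+2)$, we also see that $\sup_{B(o,r)}|\theta_y|$ is $\nu$-integrable.

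Because $u$ is harmonic, $d\theta$ is a primitive $(1,1)$-form. On a K\"ahler surface, this implies $d\theta\wedge d\theta=-|d\theta|^2\,{\rm vol}$. Lemma~\ref{lem:stokes}, applied to $\theta\wedge d\theta$, shows that $d\theta=0$.

The form $du\wedge\theta\wedge\omega$ is a positive constant $c$ times $|du|^2\,{\rm vol}$. Applying Lemma~\ref{lem:stokes} to $v\,\theta\wedge\omega$, and then Lemma~\ref{lem:dual}, we get
\begin{equation}\label{eq:energy}
c\,I(|du|^2)=I(\alpha\wedge\theta\wedge\omega)=I_N(f^*\theta\wedge f^*\omega).
\end{equation}

We show that the right side vanishes. Identify $\pi\backslash\tilde N$ with $S\times\R$, so that $t$ maps $S\times\{0\}$ to $S\times\{1\}$. The closed form $f_y^*\theta_y$ descends to $S\times\R$, and defines a class $a(y)\in H^1(S;\R)$ with $t^*a(ty)=a(y)$. By Poincar\'e recurrence, for almost every $y$ the orbit of $a(y)$ under $t^*$ returns to a bounded set infinitely often, in both directions. Since $t^*$ has no eigenvalue of modulus one (Lemma~\ref{lem:psi}), we get $a(y)=0$.

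We can therefore write $f_y^*\theta_y=dm_y$ on $S\times\R$. Set
$$
Q_j(y)=\int_{S\times\{j\}}m_y\,f_y^*\omega .
$$
Since $\tau(\rho_y)=0$, this does not depend on the additive constant in $m_y$. Hence $Q_1(ty)=Q_0(y)$, and $Q_0$ is integrable by the bound on $\theta$. By Stokes' theorem on $S\times[0,1]$, the right side of~\eqref{eq:energy} is $\pm\int_\Xi(Q_1-Q_0)\,d\nu=0$.
\end{pf}

\begin{prop}\label{prop:vanish}
For every bounded field $\beta$ of smooth closed $3$-forms, we have $I_N(f^*\beta)=0$.
\end{prop}

\begin{pf}
By Proposition~\ref{prop:constant} we have $dv=\alpha$, and the field $v+w=\chi-u$ takes its values on $\{y\}\times X$ in a single coset of $\Z$. By ergodicity, this coset does not depend on $y$. So the non-zero values of $|v+w|$ are bounded away from zero.

Since $v\in L^2$ and $w\in L^1$, the set where $v+w\neq0$ has finite measure for $I$. The field $v$ is integrable on that set by the Cauchy--Schwarz inequality, and equals $-w$ elsewhere. So $v\in L^1$. Lemma~\ref{lem:stokes} applies to $v\beta$ and gives $I(\alpha\wedge\beta)=0$. We conclude by Lemma~\ref{lem:dual}.
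\end{pf}

\subsection{The volume class}

We now construct a field that contradicts Proposition~\ref{prop:vanish}. Fix $z_0\in\tilde N={\bf H}^3_\R$, and let $c(\eta_0,\dots,\eta_3)$ be the signed volume of the geodesic simplex with vertices $\eta_iz_0$. This is a \emph{bounded} alternating invariant cocycle, and its class in $H^3(\Pi;\R)=H^3(N;\R)$ is non-zero. To a partition of unity $\phi=(\phi_\eta)_{\eta\in\Pi}$ on a manifold we associate the form
$$
\beta(\phi)=\sum_{\eta_0,\dots,\eta_3}c(\eta_0,\dots,\eta_3)\,\phi_{\eta_0}\,d\phi_{\eta_1}\wedge d\phi_{\eta_2}\wedge d\phi_{\eta_3}.
$$
For the partitions used below, $\sum_\eta|d\phi_\eta|$ is bounded, and the series can be differentiated term by term. So $\beta(\phi)$ is bounded. It is also closed: multiply $d\beta(\phi)$ by $\sum_\eta\phi_\eta=1$, and use the cocycle identity together with $\sum_\eta d\phi_\eta=0$.

The partition $\phi$ on $\Xi\times X$ thus gives a bounded field $\beta(\phi)$ of closed $3$-forms, with $f^*\beta(\phi)=\beta(\phi\circ f)$. Apply the same construction to the partition $(1-s)\,\phi\circ f+s\kappa$ on $\tilde N\times[0,1]$, and integrate over $s$. This shows that $\beta(\phi\circ f)-\beta(\kappa)$ is the differential of a bounded field of $2$-forms on $\tilde N$. Hence
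$$
I_N\big(f^*\beta(\phi)\big)=\int_N\beta(\kappa).
$$
Up to a non-zero constant, $\beta(\kappa)$ is the usual de Rham representative of the class of $c$, see~\cite{dupont}. So this integral is non-zero, contrary to Proposition~\ref{prop:vanish}. This completes the proof of Theorem~\ref{thm:bounded}.

\section{Proof of the main results}\label{sec:proofs}

\subsection{Forbidden pairs of meridians}

\begin{thm}\label{thm:forbidden}
There are open sets $U,U'\subset\PML$, both meeting the limit set of $\M$, with $\lambda^-\in U$, such that no $\rho\in\D$ kills both a simple closed curve in $U$ and a simple closed curve in $U'$.
\end{thm}

\begin{pf}
Suppose not. Let $O_n^\pm$ be bases of open neighborhoods of $\lambda^\pm$, with $O_n^+$ and $O_n^-$ having disjoint closures, and set
$$
\Sigma_n=\{\sigma\in\M:\ \sigma(O_n^+)\subset O_n^+,\ \sigma^{-1}(O_n^-)\subset O_n^-\}.
$$
This set generates $\M$. Indeed, if $s(\lambda^+)\neq\lambda^-$, then $\psi^L$ and $\psi^Ls\psi^L$ lie in $\Sigma_n$ for large $L$, by north-south dynamics. Any other element of $\M$ is a product of two such elements $s$.

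Let $F_n$ be the set of non-trivial elements of $\pi$ of word length at most $n$. Proposition~\ref{prop:word} gives $\sigma_1,\dots,\sigma_m\in\Sigma_n$. By our assumption, applied to $U=O_n^-$ and $U'=\sigma_1\cdots\sigma_m(O_n^+)$, some $\rho\in\D$ kills curves $b\in U$ and $a\in U'$. Choose $j$ so that the kernel of $\rho_n=\rho\circ\sigma_1\circ\dots\circ\sigma_j$ is disjoint from $F_n$. Then $\rho_n$ kills the curves
$$
\sigma_j^{-1}\cdots\sigma_1^{-1}(b)\in O_n^-,\qquad
\sigma_j^{-1}\cdots\sigma_1^{-1}(a)\in\sigma_{j+1}\cdots\sigma_m(O_n^+)\subset O_n^+ .
$$
So $(\rho_n)$ is a $\psi$-sequence, and $\tau(\rho_n)=0$. Proposition~\ref{prop:limit} now contradicts Theorem~\ref{thm:bounded}.
\end{pf}

Theorem~\ref{thm:pattern} is the case $\M=\Mod(S)$. Indeed, $\pi$ surjects onto $\pi_1(M)$, so a non-elementary discrete representation of $\pi_1(M)$ gives an element of $\D$ that kills the meridians of both sides.

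For $z\in\PML$, we define an open set
$$
\cO(z)=\bigcup\,\{h^{-1}U':\ h\in\M,\ hz\in U\}.
$$
We have $\cO(hz)=h\cO(z)$ for $h\in\M$. If $b$ and $a\in\cO(b)$ are simple closed curves, then no $\rho\in\D$ kills both.

Every point of $\PML$ can be moved into $U$ by an element of $\M$: move it off $\lambda^+$, then apply a negative power of $\psi$. By compactness, there are $h_1,\dots,h_r\in\M$ such that
\begin{equation}\label{eq:finite}
\text{every $\cO(z)$ contains one of the sets $h_i^{-1}U'$.}
\end{equation}

Finally, if $\Gamma$ is elementary, then $\Omega$ is a sphere with at most two punctures, so $\Gamma\backslash\Omega$ has virtually nilpotent fundamental group. Thus a uniformization of a hyperbolic manifold of finite volume has non-elementary holonomy. In Theorems~\ref{thm:random} and~\ref{thm:knots}, the claims about uniformizations therefore follow from the other claims.

\subsection{Random Heegaard splittings}

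We prove Theorem~\ref{thm:random}, taking $\M=\Mod(S)$. Fix a meridian $b$ of $H$ and a meridian $a$ of $C_k$.

By Kaimanovich and Masur~\cite{km}, for any point $x$ of Teichm\"uller space, $w_nx$ converges almost surely to a uniquely ergodic minimal lamination $\xi\in\PML$, whose law $\nu_\infty$ is stationary. The curves $w_na$ have constant length on the surfaces $w_nx$, so their accumulation points have zero intersection with $\xi$. Hence $w_na\to\xi$.

The support of $\nu_\infty$ is invariant under $\Mod(S)$, so it is all of $\PML$. By~\eqref{eq:finite}, there is a $\delta>0$ with $\nu_\infty(\cO(z))\geq\delta$ for all $z$. Therefore
$$
\mathbb P\big(\xi\in\cO(b)\ \big|\ s_1,\dots,s_n\big)=\nu_\infty\big(w_n^{-1}\cO(b)\big)=\nu_\infty\big(\cO(w_n^{-1}b)\big)\geq\delta .
$$
By L\'evy's zero-one law, the left side converges almost surely to the indicator of the event $\xi\in\cO(b)$. So that event has probability one. Almost surely, $w_na\in\cO(b)$ for all large $n$, and then every discrete representation of $\pi_1(M_k(w_n))$ is elementary.

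It remains to check hyperbolicity. Maher~\cite{maher} showed that the Hempel distance of the splitting of $M_0(w_n)$ tends to infinity in probability. The distance for $M_k(w_n)$ is at least as large, since meridians of $C_k$ are meridians of $C_0$. A manifold with a splitting of distance at least three contains no essential sphere, disk, annulus or torus, and is not Seifert fibered~\cite{hempel},~\cite{scharlemann}. By geometrization, its interior is hyperbolic of finite volume. \hfill$\Box$

\begin{rmk}
A closed spherical CR manifold with amenable holonomy is finitely covered by $S^3$, $S^1\times S^2$ or a nilmanifold~\cite{miner}. So for $k=0$, the manifolds of Theorem~\ref{thm:random} carry no spherical CR structure with discrete holonomy at all. In particular, the connectedness of $\Omega$ plays no role in the closed case.
\end{rmk}

\subsection{Knots in the sphere}

We prove Theorem~\ref{thm:knots}, taking $g=t+1$ and $\M=\Mod(V)$. Let $K_0$ be the core of a handle of $V$, and let $V_0$ be the compression body obtained from $V$ by drilling out $K_0$. For $h\in\Mod(V)$, the exterior of the knot $h(K_0)\subset S^3$ is $H\cup_Sh(V_0)$.

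Let $\Delta(H)$ and $\Delta(V_0)$ be the closures in $\PML$ of the sets of meridians of $H$ and $V_0$. We use two results from Minsky, Moriah and Schleimer~\cite{mms}:
\begin{itemize}
\item some pseudo-Anosov element of $\Mod(V)$ has its repelling point outside $\Delta(V_0)$ (proof of their Theorem~3.1);
\item if $\theta$ is pseudo-Anosov, with $\theta^+\notin\Delta(H)$ and $\theta^-\notin\Delta(V_0)$, then the distance of the splitting $H\cup_S\theta^n(V_0)$ tends to infinity (their Lemma~2.1, due to Hempel and Kobayashi).
\end{itemize}

Fix a meridian $b$ of $H$. A Schottky representation of $\pi_1(H)$ gives an element of $\D$ that kills every meridian of $H$. So the open set $\cO(b)$ contains no such meridian, and it is disjoint from $\Delta(H)$. It meets the limit set of $\Mod(V)$ by~\eqref{eq:finite}, and so does the complement of $\Delta(V_0)$. Hence there is a pseudo-Anosov $\theta\in\Mod(V)$ with
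$$
\theta^+\in\cO(b),\qquad\theta^-\notin\Delta(V_0).
$$

Set $K_n=\theta^n(K_0)$, and let $a$ be a meridian of $V_0$. For large $n$ we have $\theta^na\in\cO(b)$, so every discrete representation of $\pi_1(S^3\setminus K_n)$ is elementary. The same holds for the Dehn fillings, whose groups are quotients of the knot group.

The distance of the splitting tends to infinity, so $K_n$ is hyperbolic for large $n$. By Scharlemann and Tomova~\cite{st}, a splitting of genus $g$ and distance greater than $2g$ is the unique splitting of minimal genus. So $K_n$ has tunnel number $g-1=t$, and the distance is an invariant of $K_n$. In particular, infinitely many of these knots are distinct. \hfill$\Box$

\end{document}
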